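# Point sets with star discrepancy $o(n^{-1}(\log n)^{d-1})$ and numerical integration on $\mathbb R^d$ with Gaussian measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 3$ and $n\ge 3$ we prove that the unit $d$-cube contains an $n$-point set with star discrepancy at most $C_d\,n^{-1}(\log n)^{d-9/8}(\log\log n)^2$. This lowers the exponent $d-1$ attained by Halton in 1960 and disproves the conjecture that it is optimal. The same saving holds for infinite sequences in every dimension at least two. The sets come from digital nets in a prime base that grows with $n$, whose generating matrix is drawn at random under local constraints. As an application we obtain quadratures of this order for the Gaussian measure on $\mathbb R^d$ and integrands with integrable mixed derivatives.

**Keywords and Phrases:** Star discrepancy; Multivariate numerical integration; Quasi-Monte Carlo quadrature; Gaussian measure; Digital nets; Asymptotic order of convergence.

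**MSC (2020):** 11K38; 65D30; 65D32; 41A55.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$ and let $g$ be its density. We are concerned with approximating

$$
I(f):=\int_{\mathbb R^d}f(\boldsymbol x)\,\gamma(\mathrm d\boldsymbol x)
\qquad\text{by}\qquad
I_n(f):=\frac1n\sum_{i=1}^n f(\boldsymbol x_i).
\tag{1.1}
$$

For integrands of bounded mixed variation, the error is governed by how accurately the nodes reproduce the measure of orthants. Applying the normal distribution function to each coordinate turns this quantity into the star discrepancy of a family $P$ of $n$ points in the unit cube,

$$
D^*(P):=\sup_{\boldsymbol x\in[0,1]^d}\Big|\frac{|P\cap[\boldsymbol 0,\boldsymbol x)|}{n}-x_1\cdots x_d\Big|,
\qquad
D^*_n(d):=\inf_{|P|=n}D^*(P).
$$

Dũng and Nguyen [9] showed that optimal quadratures with arbitrary weights have error of order $n^{-\alpha}(\log n)^{(d-1)/2}$ on the Gaussian-weighted Sobolev spaces $W^\alpha_p(\mathbb R^d,\gamma)$ of mixed smoothness, for $1<p<\infty$. Fractional smoothness is considered in [15]. Their method assembles optimal rules for the cube, and such rules are known in that range of $p$. At the endpoint $p=\alpha=1$, the problem on the cube with equal weights is that of determining $D_n^*(d)$; see [10, Chapter 8].

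The classical bounds, due to Roth [17] and Halton [11], are

$$
n^{-1}(\log n)^{\frac{d-1}2}\ll D^*_n(d)\ll n^{-1}(\log n)^{d-1}.
\tag{1.2}
$$

Schmidt [18] proved that the upper bound is sharp for $d=2$. For $d\ge3$, closing the gap is known as the great open problem of discrepancy theory [2, 13], and the traditional conjecture is that the upper bound remains sharp. Bilyk, Lacey and Vagharshakyan [4] raised Roth's exponent by a positive amount. The analogy with the small ball problem suggests the competing exponent $d/2$; for recent progress on that problem see [5]. The nets of Sobol', Faure and Niederreiter [8, 14] attain the upper bound in (1.2), and much work has gone into the constant. To our knowledge, its order has not been improved for point sets in any dimension.

The purpose of this paper is to show that the exponent $d-1$ is not optimal for any $d\ge3$. Put

$$
\Lambda_d(n):=(\log n)^{d-\frac98}(\log\log n)^2,\qquad n\ge3.
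$$

Our main result (Theorem 2.7) is

$$
D^*_n(d)\ll n^{-1}\Lambda_d(n),\qquad d\ge3.
\tag{1.3}
$$

For every $s\ge2$ we also obtain an infinite sequence in $[0,1]^s$ whose first $n$ terms $P_n$ satisfy

$$
D^*(P_n)\ll n^{-1}(\log n)^{s-\frac18}(\log\log n)^2 .
\tag{1.4}
$$

This disproves the corresponding conjecture that $D^*(P_n)\gg n^{-1}(\log n)^s$ infinitely often for every sequence. Finally, the rate (1.3) is attained by quadratures (1.1) on functions of bounded mixed variation, and by quadratures with positive weights on Gaussian-weighted Sobolev spaces with $p=\alpha=1$ and a wider weight.

The proof uses a digital net with $b^L$ points. We split its discrepancy function into a martingale and a drift.

- The generating matrix has about $L^2$ independent entries, whereas the number of boxes to be tested is only $b^{dL}$. A union bound therefore preserves part of the square-root cancellation in the martingale.
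- The drift has order $L^{d-1}$ for a fixed base, which gives no gain. We show that it grows more slowly than $(\log b)^{d-1}$ as a function of the base, and we let $b$ tend to infinity.

For large $b$ the martingale increments have heavy tails. The main work is to remove these tails by conditioning without creating a large new drift.

Several ingredients have predecessors. Digital nets, their duals and their expansions in characters are standard [7, 8, 14]. Small denominators of the kind met in Subsection 2.2 are central in the work of Beck [1] and Bykovskii [6]. Lemma 2.2 adapts Telyakovskii's bound for hyperbolic partial sums of sine series [19]. Lemma 2.3 plays the role that Rogers' second moment formula [16] plays for real lattices. The exponential martingale inequality we use is that of Bercu and Touati [3]. All of these steps are proved below in the form required.

Section 2 contains the construction and the proofs of (1.3) and (1.4). Section 3 treats integration with respect to $\gamma$. In Section 4 we compare the result with known lower bounds and say what remains open.

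**Notation.** We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, where $C$ depends only on $d$ (and on $\theta$ in Section 3). In particular, $C$ never depends on the base $b$. The relation $A\asymp B$ means $A\ll B\ll A$. We put $a_+:=\max(a,0)$ and $|\boldsymbol j|:=\sum_l j_l$. For an odd prime $b$, the field with $b$ elements is $\mathbb F_b$, and $\chi(a):=\exp(2\pi\mathrm i a/b)$. Digits are represented in $\{0,\dots,b-1\}$ and frequencies in $(-b/2,b/2)$.

## 2. Star discrepancy

Throughout this section $d\ge3$, and $n$ is sufficiently large in terms of $d$. Choose a prime $b$ between $\exp((\log n)^{1/8})$ and twice this number, and set

$$
w:=\log b,\qquad L:=\lceil (\log n)/w\rceil,\qquad N:=b^L,
$$

$$
R:=\lceil w^2\rceil,\qquad J:=RL^{d-3},\qquad T:=Jw^{d+1},\qquad K:=w^{4d+4}.
$$

Then $N\ge n$, $L\asymp w^7$ and $d<R<L$. The bound we aim at is

$$
E:=L^{d-1}w^{d-2}(\log w)^2\asymp\Lambda_d(n).
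\tag{2.1}
$$

### 2.1. Digital nets in a large base

Let $M$ be a matrix over $\mathbb F_b$ with columns $M_1,\dots,M_L$. Its rows are indexed by the pairs $(l,i)$, $2\le l\le d$, $1\le i\le L$, in lexicographic order. Let $\sigma\in\mathbb F_b^{(d-1)L}$. To $v\in\mathbb F_b^L$ we attach the point $\boldsymbol y$ given by

$$
y_{1,i}:=v_i,\qquad y_{l,i}:=(\sigma+Mv)_{l,i}\quad(l\ge2),\qquad
y_l:=\sum_{i=1}^L y_{l,i}b^{-i}+\frac1{2N}.
$$

Denote the set of these $N$ points by $X$, and put

$$
\Delta(\boldsymbol x):=|X\cap[\boldsymbol 0,\boldsymbol x)|-Nx_1\cdots x_d .
$$

A *shape* is a vector $\boldsymbol j\in\{0,\dots,L\}^d$. A box of shape $\boldsymbol j$ is a product of $b$-adic intervals of lengths $b^{-j_l}$.

For $\boldsymbol j'=(j_2,\dots,j_d)$ with $|\boldsymbol j'|\le L$, let $M[\boldsymbol j']$ be the square submatrix formed by the rows $(l,i)$ with $i\le j_l$ and the last $|\boldsymbol j'|$ columns. We say that $G_s$ holds if $M[\boldsymbol j']$ is invertible whenever $|\boldsymbol j'|\le L-s$. This condition depends only on the columns with index greater than $s$.

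If $G_0$ holds, then every box of shape $\boldsymbol j$ with $|\boldsymbol j|=L$ contains exactly one point of $X$. Indeed, the box fixes $v_1,\dots,v_{j_1}$, and the remaining digits solve a system with matrix $M[\boldsymbol j']$. In that case, rounding $\boldsymbol x$ down to the grid

$$
\mathbb G:=\{0,1/N,\dots,1-1/N\}^d
$$

changes $\Delta(\boldsymbol x)$ by at most $d$.

For a shape $\boldsymbol j$ put

$$
u(\boldsymbol j):=\{l:j_l\ge1\},\qquad r(\boldsymbol j):=L-\sum_{l=1}^d(j_l-1)_+ .
$$

We call $\boldsymbol j$ *critical* if $|\boldsymbol j|>L$ and $r(\boldsymbol j)\ge1$. Then $1\le r(\boldsymbol j)\le d-1$, and there are $O(L^{d-1})$ critical shapes. We write $u$ and $r$ when the shape is clear.

Given a row vector $k=(k_{l,i})_{l\ge2}\in\mathbb F_b^{(d-1)L}$, define $k_{1,s}:=-kM_s$. We say that $k$ *has shape* $\boldsymbol j$ if, for each $l=1,\dots,d$, the last nonzero entry of $(k_{l,i})_i$ is in position $j_l$. Here $j_l=0$ means that there is no such entry. The *leading digits* of $k$ are

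$$
\boldsymbol t(k):=(k_{l,j_l})_{l\in u}.
$$

Let $m_{\boldsymbol j}(\boldsymbol t)$ be the number of vectors of shape $\boldsymbol j$ with leading digits $\boldsymbol t$. It is unchanged when $\boldsymbol t$ is multiplied by an element of $\mathbb F_b^*$. We write $\Pi(\boldsymbol t):=\prod_l|t_l|$.

Fix $\boldsymbol x\in\mathbb G$, with digits $x_{l,i}$, and define $z=z(\boldsymbol x)\in\mathbb F_b^{(d-1)L}$ by

$$
z_{l,i}:=\sigma_{l,i}+\big(M(x_{1,s})_{s=1}^L\big)_{l,i}-x_{l,i}.
\tag{2.2}
$$

For $i\ge1$, with $A:=x_{l,i}$ and $\xi$ the fractional part of $b^ix_l$, consider the function on $\mathbb F_b$

$$
\varphi_{l,i}(a):=\mathbf 1[a\in\{-A,\dots,-1\}]+\xi\,\mathbf 1[a=0]-\frac{A+\xi}b .
$$

It has mean zero and $|\varphi_{l,i}|\le1$. Its Fourier coefficients satisfy

$$
\widehat\varphi_{l,i}(t)=\frac1b\Big(\xi+\sum_{a=1}^A\chi(ta)\Big),\qquad
|\widehat\varphi_{l,i}(t)|\le\frac1{|t|},\qquad 0<|t|<b/2.
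\tag{2.3}
$$

Put $\widehat\varphi_{\boldsymbol j}(\boldsymbol t):=\prod_{l\in u}\widehat\varphi_{l,j_l}(t_l)\prod_{l\notin u}x_l$, so that $|\widehat\varphi_{\boldsymbol j}(\boldsymbol t)|\le1/\Pi(\boldsymbol t)$.

**Lemma 2.1.** *If $G_0$ holds, then for every $\boldsymbol x\in\mathbb G$,*

$$
\Delta(\boldsymbol x)=\sum_{\boldsymbol j\ \mathrm{critical}}b^{r(\boldsymbol j)}\sum_{k\ \mathrm{of\ shape}\ \boldsymbol j}\widehat\varphi_{\boldsymbol j}(\boldsymbol t(k))\,\chi(k\cdot z)+O(L^{d-1}).
\tag{2.4}
$$

*Proof.* Let $F_{l,i}$ be the function obtained by averaging $\mathbf 1_{[0,x_l)}$ over the $b$-adic intervals of length $b^{-i}$. Put $F_{l,-1}:=0$ and $\psi_{l,i}:=F_{l,i}-F_{l,i-1}$. Then $\mathbf 1_{[0,x_l)}=\sum_{i=0}^L\psi_{l,i}$ and $\psi_{l,0}=x_l$. Hence

$$
\Delta(\boldsymbol x)=\sum_{\boldsymbol j\ne\boldsymbol 0}\Delta_{\boldsymbol j},\qquad
\Delta_{\boldsymbol j}:=\sum_{\boldsymbol y\in X}\prod_{l=1}^d\psi_{l,j_l}(y_l).
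$$

If $0<|\boldsymbol j|\le L$, the product has mean zero and is constant on the boxes of shape $\boldsymbol j$. These boxes contain equally many points, so $\Delta_{\boldsymbol j}=0$.

Next consider the shapes with $r(\boldsymbol j)\le0$. For fixed $j_2,\dots,j_d$, the admissible $j_1$, if any, form an interval $\{j_1^*,\dots,L\}$. The sum of $\psi_{1,j_1}$ over this interval is $\mathbf 1_{[0,x_1)}-F_{1,j_1^*-1}$. This function is bounded by $1$ and is supported in one $b$-adic interval of length $b^{-(j_1^*-1)_+}$. Similarly, $\psi_{l,j_l}$ is bounded by $1$ and supported in one $b$-adic interval of length $b^{-(j_l-1)_+}$. The product is therefore supported in a $b$-adic box of volume at most $b^{-L}$, which contains at most one point of $X$. So these shapes contribute at most $(L+1)^{d-1}$ in total.

It remains to evaluate $\Delta_{\boldsymbol j}$ for critical $\boldsymbol j$. For $i\ge1$, the value $\psi_{l,i}(y_l)$ is $\varphi_{l,i}(y_{l,i}-x_{l,i})$ if the first $i-1$ digits of $y_l$ and $x_l$ agree, and is zero otherwise. Thus

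$$
\psi_{l,i}(y_l)=b^{1-i}\sum_{\kappa\in\mathbb F_b^i,\ \kappa_i\ne0}\widehat\varphi_{l,i}(\kappa_i)\,
\chi\Big(\sum_{h\le i}\kappa_h(y_{l,h}-x_{l,h})\Big).
$$

Replace the parameter $v$ by $v+(x_{1,s})_s$. The digit differences between $\boldsymbol y$ and $\boldsymbol x$ become $v$ in the first coordinate and $z+Mv$ in the others. Multiplying the expansions and summing over $v$ gives the term indexed by $\boldsymbol j$ in (2.4). ∎

### 2.2. Leading digits

Let $\mathcal T:=\{\boldsymbol t\in\mathbb Z^d:0<|t_l|<b/2\text{ for all }l\}$. If $H_1,\dots,H_d\in[1,b/2)$ are powers of two, the *cell* $\boldsymbol H$ consists of those $\boldsymbol t\in\mathcal T$ with $H_l\le|t_l|<2H_l$ for all $l$. It has $O(\Pi(\boldsymbol H))$ elements. There are $O(w^d)$ cells, and $O(w^{d-1})$ of them have any given value of $\Pi(\boldsymbol H)$. The cell containing $\boldsymbol t$ is denoted by $\boldsymbol H(\boldsymbol t)$.

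For $1\le r\le d-1$ we distinguish the *bad*, *forbidden*, *exceptional* and *allowed* vectors:

$$
\begin{aligned}
\mathcal B_r&:=\{\boldsymbol t\in\mathcal T:\ \Pi(\boldsymbol H(\boldsymbol t))\le b^r/T\},\\
\mathcal F_r&:=\{\boldsymbol t\in\mathcal T:\ \boldsymbol t/\gcd(t_1,\dots,t_d)\in\mathcal B_r\},\\
\mathcal E_r&:=\{\boldsymbol t\in\mathcal T\setminus\mathcal F_r:\ \Pi(\boldsymbol H(\boldsymbol t))\le Kb^r/T,\ \ \max_l|t_l|>b/K\},\\
\mathcal A_r&:=\mathcal T\setminus(\mathcal F_r\cup\mathcal E_r).
\end{aligned}
$$

Note that $\mathcal B_r\subset\mathcal F_r$. Counting cells gives

$$
|\mathcal B_r|\ll\frac{w^{d-1}b^r}T,\qquad
\sum_{\boldsymbol t\in\mathcal T\setminus\mathcal B_r}\frac1{\Pi(\boldsymbol t)^{2}}\ll\frac{w^{d-1}T}{b^r},\qquad
\sum_{\boldsymbol t\in\mathcal E_r}\frac1{\Pi(\boldsymbol t)}\ll w^{d-2}(\log w)^2.
\tag{2.5}
$$

For the last estimate, observe that one side of a cell meeting $\mathcal E_r$ has $O(\log K)$ possible values. Once $d-2$ further sides are chosen, the last one also has $O(\log K)$ possible values.

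The next lemma controls the drift. Estimating the sum term by term would give only $O(w^d)$.

**Lemma 2.2.** *If all $j_l\ge1$, then for all $\boldsymbol x\in\mathbb G$, $\boldsymbol a\in\mathbb F_b^d$ and $1\le r\le d-1$,*

$$
\sum_{\boldsymbol t\in\mathcal A_r}\widehat\varphi_{\boldsymbol j}(\boldsymbol t)\chi(\boldsymbol t\cdot\boldsymbol a)\ll w^{d-2}(\log w)^2 .
$$

*Proof.* The same sum over all of $\mathcal T$ equals $\prod_l\varphi_{l,j_l}(a_l)$ and is bounded by $1$. The sum over $\mathcal E_r$ is covered by (2.5). We show that the sum over $\mathcal F_r$ is $O(1)$.

Write $\varphi$ for any of the $\varphi_{l,i}$. By (2.3), for $0<t<b/2$,

$$
2\operatorname{Re}\big(\widehat\varphi(t)\chi(ta)\big)
=\frac{\sin(t\phi_1)-\sin(t\phi_2)}{b\sin(\pi t/b)}+O(b^{-1})
=\frac{\sin(t\phi_1)-\sin(t\phi_2)}{\pi t}+O(b^{-1}),
$$

where $\phi_1=\pi(2a+2A+1)/b$ and $\phi_2=\pi(2a+1)/b$.

Let $\delta$ be the distance from a real number $\phi$ to $2\pi\mathbb Z$, and let $\mathcal I\subset[Y,2Y)$ be an interval of positive integers. The inequality $|\sin t\phi|\le t\delta$ and Abel summation give

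$$
\sum_{t\in\mathcal I}\frac{\sin t\phi}t\ll\min\big(Y\delta,(Y\delta)^{-1}\big).
$$

These bounds have a bounded sum when $Y$ runs through a geometric progression of ratio $2$. Consequently, for all positive integers $c$ and $h$,

$$
\sum_{\nu\ge0}\Bigg|\sum_{\substack{2^\nu\le h|t|<2^{\nu+1}\\ ch|t|<b/2}}\widehat\varphi(cht)\chi(chta)\Bigg|\ll\frac1{ch}.
\tag{2.6}
$$

Here we also used that there are at most $b/(ch)$ error terms $O(b^{-1})$.

Every element of $\mathcal F_r$ is uniquely a positive integer $c$ times a primitive vector in $\mathcal B_r$. By Möbius inversion, the sum over $\mathcal F_r$ equals

$$
\sum_{c,h\ge1}\mu(h)\sum_{\substack{\boldsymbol t\in\mathbb Z^d:\ h\boldsymbol t\in\mathcal B_r\\ ch\boldsymbol t\in\mathcal T}}\widehat\varphi_{\boldsymbol j}(ch\boldsymbol t)\chi(ch\,\boldsymbol t\cdot\boldsymbol a).
$$

The set $\mathcal B_r$ is a union of cells, and the inner sum restricted to one cell factors over the coordinates. By (2.6), the inner sum is $O((ch)^{-d})$. This is summable over $c$ and $h$. ∎

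Write $\boldsymbol t\sim\tilde{\boldsymbol t}$ if $\tilde{\boldsymbol t}\equiv\lambda\boldsymbol t\pmod b$ for some $\lambda\in\mathbb F_b^*$. Let $\mathcal N(\boldsymbol H,\tilde{\boldsymbol H})$ be the number of pairs $\boldsymbol t\sim\tilde{\boldsymbol t}$, in the cells $\boldsymbol H$ and $\tilde{\boldsymbol H}$ respectively, that are linearly independent over $\mathbb Q$.

**Lemma 2.3.** *With $Q:=\Pi(\boldsymbol H)\Pi(\tilde{\boldsymbol H})$ and $\omega:=b^{-1}\max_l(H_l\tilde H_l)^{1/2}$, we have*

$$
\mathcal N(\boldsymbol H,\tilde{\boldsymbol H})\ll Qb^{1-d}+w^2Q^{1/2}\big(\omega+b^{-1/4}\big).
$$

*Proof.* For $\lambda\in\mathbb F_b^*$, the lattice $\Gamma_\lambda:=\{(q,p)\in\mathbb Z^2:p\equiv\lambda q\pmod b\}$ has determinant $b$. Let $N_l(\lambda)$ be the number of its points with

$$
0<|q|<\min(2H_l,b/2),\qquad 0<|p|<\min(2\tilde H_l,b/2).
$$

A given $\lambda$ accounts for at most $\prod_lN_l(\lambda)$ pairs, so we may assume that all the factors are positive. Each point $(q,p)$ determines $\lambda$. Therefore

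$$
\sum_\lambda N_l(\lambda)\ll H_l\tilde H_l,\qquad \sum_\lambda\frac1{\kappa(\lambda)}\ll w^2,
\tag{2.7}
$$

where $\kappa(\lambda)$ is the minimum of $|qp|$ over the points of $\Gamma_\lambda$ with $0<|q|,|p|<b/2$.

Call the coordinate $l$ *thin* for $\lambda$ if the points counted by $N_l(\lambda)$ lie on one line through the origin. They are then multiples of a primitive vector $(q_l,p_l)$ of $\Gamma_\lambda$, and

$$
N_l(\lambda)\ll\min\Big(\frac{H_l}{|q_l|},\frac{\tilde H_l}{|p_l|}\Big)
\le\Big(\frac{H_l\tilde H_l}{|q_lp_l|}\Big)^{1/2}
\le\Big(\frac{H_l\tilde H_l}{\kappa(\lambda)}\Big)^{1/2}.
$$

If $l$ is not thin, Pick's formula applied to the convex hull of these points gives

$$
N_l(\lambda)\ll H_l\tilde H_l/b\le\omega\,(H_l\tilde H_l)^{1/2}.
$$

We sort the values of $\lambda$ by their set of thin coordinates.

If at most one coordinate is thin, use the first estimate in (2.7) for one coordinate and the bound $H_l\tilde H_l/b$ for the other $d-1$, which may be taken not thin. The total is $O(Qb^{1-d})$.

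If at least two coordinates are thin and at least one is not, then $\prod_lN_l(\lambda)\ll Q^{1/2}\omega/\kappa(\lambda)$. The total is $O(w^2Q^{1/2}\omega)$.

Suppose that all coordinates are thin. If their $d$ lines coincide, the resulting pairs are dependent over $\mathbb Q$ and are not counted. Otherwise, for some $l$ and $l'$,

$$
b\le|q_lp_{l'}-q_{l'}p_l|\le2|q_lp_l|\,|q_{l'}p_{l'}|.
$$

So one of the products $|q_lp_l|$ is at least $(b/2)^{1/2}$. At least two other coordinates remain because $d\ge3$, and hence $\prod_lN_l(\lambda)\ll Q^{1/2}b^{-1/4}/\kappa(\lambda)$. Summing with (2.7) completes the proof. ∎

**Lemma 2.4.** *For $1\le r\le d-1$,*

$$
\sum_{\substack{\boldsymbol t\in\mathcal A_r,\ \tilde{\boldsymbol t}\in\mathcal B_r\\ \boldsymbol t\sim\tilde{\boldsymbol t}}}\frac1{\Pi(\boldsymbol t)}\ll w^{d-2},
\qquad\quad
b^r\sum_{\substack{\boldsymbol t,\tilde{\boldsymbol t}\in\mathcal A_r\\ \boldsymbol t\sim\tilde{\boldsymbol t}}}\frac1{\Pi(\boldsymbol t)\Pi(\tilde{\boldsymbol t})}\ll Jw^{2d}.
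\tag{2.8}
$$

*Proof.* Let the cell $\boldsymbol H$ meet $\mathcal A_r$. Then $\Pi(\boldsymbol H)>b^r/T$. Moreover, either $\Pi(\boldsymbol H)>Kb^r/T$, or all $H_l\le b/K$, in which case $\omega\le K^{-1/2}$. We have $b^{-1/4}\le K^{-1/2}$ and $w^2K^{-1/2}=w^{-2d}$. In both cases Lemma 2.3 therefore gives, for every $\tilde{\boldsymbol H}$,

$$
\frac{\mathcal N(\boldsymbol H,\tilde{\boldsymbol H})}{\Pi(\boldsymbol H)}
\ll\frac{\Pi(\tilde{\boldsymbol H})}{b^r}+w^{-2d}\Big(\frac{T\,\Pi(\tilde{\boldsymbol H})}{b^r}\Big)^{1/2}.
\tag{2.9}
$$

Every pair in the first sum of (2.8) is independent over $\mathbb Q$, since only one of its two vectors lies in $\mathcal F_r$. Summing (2.9) over $\boldsymbol H$ and over the cells $\tilde{\boldsymbol H}$ contained in $\mathcal B_r$ gives $O(w^{2d-1}/T+1)$. This is $O(w^{d-2})$.

In the second sum we have $\Pi(\tilde{\boldsymbol H})>b^r/T$. By (2.9), the pairs that are independent over $\mathbb Q$ contribute $O(w^{2d}+T)$. Each remaining pair consists of two integer multiples of a primitive vector outside $\mathcal B_r$. By (2.5), these pairs contribute $O(w^{d-1}T)=O(Jw^{2d})$. ∎

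### 2.3. Choosing the generating matrix

Divide the columns of $M$ into *strips*

$$
\{s\ge1:\ s_0-R<s\le s_0\},\qquad s_0=L,\ L-R,\ L-2R,\dots
$$

A *block* is the part of one row that lies in one strip. There are $O(L^2/R)$ blocks. We order them by decreasing $s_0$, and within a strip by the order of the rows. They will be drawn one after another in this order.

Let $\beta$ be the block in row $(d,i)$ and in the strip ending at $s_0$. We *assign* to it the set $\mathcal J_\beta$ of critical shapes with

$$
j_l\ge1\ \text{ for all } l,\qquad j_d=i,\qquad s_0-R<j_1\le s_0-d .
$$

For blocks in rows $(l,i)$ with $l<d$ we put $\mathcal J_\beta:=\emptyset$. The sets $\mathcal J_\beta$ are disjoint, and $|\mathcal J_\beta|\ll J$. For $\boldsymbol j\in\mathcal J_\beta$, the vectors of shape $\boldsymbol j$ and their leading digits are determined by $\beta$ and the earlier blocks.

An unassigned critical shape either has a zero component, or has $j_1$ among the last $d$ columns of a strip. There are $O(L^{d-1}/R)$ such shapes.

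We need a counting fact. Let $\boldsymbol j$ be critical, let $\min(L,j_1+d)\le s_0\le L$, and assume $G_{s_0}$. Put $q:=s_0-(j_1-1)_+$. Let $V$ be the space of vectors $k$ that are supported on the rows $(l,i)$ with $i\le j_l$ and satisfy $kM_s=0$ for all $s>s_0$. Then

$$
\text{every fibre of the map } V\ni k\mapsto(k_{l,j_l})_{l\in u\setminus\{1\}}\text{ has exactly } b^{q-r}\text{ elements.}
\tag{2.10}
$$

Indeed, after the leading entries are prescribed there remain $L-r-(j_1-1)_+\ge L-s_0$ free entries. By $G_{s_0}$, the $L-s_0$ equations have full rank in these entries.

An element of $V$ with nonzero leading entries has shape $\boldsymbol j$ and first leading digit $t_1$ precisely when the $q$ equations

$$
kM_s=0\quad(j_1<s\le s_0),\qquad kM_{j_1}=-t_1
\tag{2.11}
$$

hold. The last equation is omitted if $j_1=0$.

Denote by $\mathbb P^0_\beta$ and $\mathbb E^0_\beta$ probability and expectation when the blocks before $\beta$ are fixed and $\beta$ is uniformly distributed. In statements about a block, $s_0$ is the end of its strip.

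**Lemma 2.5.** *Let $\boldsymbol j\in\mathcal J_\beta$, assume $G_{s_0}$, and fix $z\in\mathbb F_b^{(d-1)L}$. There exist $\varepsilon\in\{0,1\}$ and $\boldsymbol a\in\mathbb F_b^d$ such that, for every function $F$ on $\mathcal T$,*

$$
\mathbb E^0_\beta\Big[b^r\sum_{k\ \mathrm{of\ shape}\ \boldsymbol j}F(\boldsymbol t(k))\chi(k\cdot z)\Big]
=\varepsilon\sum_{\boldsymbol t\in\mathcal T}F(\boldsymbol t)\chi(\boldsymbol t\cdot\boldsymbol a).
$$

*In particular, $\mathbb E^0_\beta\, m_{\boldsymbol j}(\boldsymbol t)=b^{-r}$ for every $\boldsymbol t\in\mathcal T$.*

*Proof.* If $k\in V$ and $k_{d,j_d}\ne0$, then (2.11) prescribes $q$ entries of $\beta$, so it has probability $b^{-q}$. It remains to sum $\chi(k\cdot z)$ over a fibre in (2.10).

If this character is nontrivial on the kernel of the map, every such sum vanishes, and we take $\varepsilon=0$. Otherwise $k\cdot z=\sum_{l\ge2}a_lk_{l,j_l}$ on $V$ for suitable $a_2,\dots,a_d$. With $a_1:=0$, the sum over the fibre is then $b^{q-r}\chi(\boldsymbol t\cdot\boldsymbol a)$. For the last assertion take $z=0$. ∎

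Let $B_\beta$ be the event that $G_{s_0}$ holds and $m_{\boldsymbol j}(\boldsymbol t)>0$ for some $\boldsymbol j\in\mathcal J_\beta$ and some $\boldsymbol t\in\mathcal B_{r(\boldsymbol j)}$. By Lemma 2.5 and (2.5), whatever the earlier blocks are,

$$
\mathbb P^0_\beta(B_\beta)\ll Jw^{d-1}/T=w^{-2}.
$$

In particular, this probability is at most $1/2$.

We can now define the random net. **Draw each block $\beta$ uniformly, conditioned on the complement of $B_\beta$, and draw $\sigma$ uniformly and independently of $M$.** We write $\mathbb P$ and $\mathbb E$ for this law, and $\mathbb E_\beta$ for conditional expectation given the earlier blocks.

The conditional law of each block has density at most $2$ with respect to the uniform law. This has the following consequence.

**(P)** Let $k\ne0$ be fixed, and prescribe $kM_s$ for $q$ columns of one strip. This event is determined once the block of that strip in the last nonzero position of $k$ has been drawn. Given the blocks before that one, its probability is at most $2b^{-q}$.

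For each block define

$$
S_\beta:=\mathbf 1_{G_{s_0}}\sum_{\boldsymbol j\in\mathcal J_\beta}b^{r(\boldsymbol j)}\sum_{\boldsymbol t\in\mathcal A_{r(\boldsymbol j)}}\frac{m_{\boldsymbol j}(\boldsymbol t)}{\Pi(\boldsymbol t)} .
$$

**Lemma 2.6.** *The random matrix $M$ has the following properties.*

(i) $\mathbb P(G_0)\ge1-2(L+1)^{d-1}/b$.

(ii) $\mathbb E[\mathbf 1_{G_0}m_{\boldsymbol j}(\boldsymbol t)]\le4b^{-r(\boldsymbol j)}$ *for every critical $\boldsymbol j$ and every $\boldsymbol t$.*

(iii) $\mathbb E\,\mathbb E^0_\beta[S_\beta\mathbf 1_{B_\beta}]\ll Jw^{d-2}$ *and* $\mathbb E\,\mathbb E^0_\beta[S_\beta^2]\ll J^2w^{2d}$ *for every block $\beta$.*

*Proof.* (i) If $G_0$ fails, take a singular matrix $M[\boldsymbol j']$ of least size. Deleting its last row and its first column leaves an invertible, possibly empty, matrix of the same kind. So $\det M[\boldsymbol j']$ is a nonconstant affine function of the corner entry. All other entries of $M[\boldsymbol j']$ belong to the block of this entry or to earlier blocks. For each $\boldsymbol j'$, this situation therefore has probability at most $2/b$.

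(ii) Let $s_0$ be the end of the strip containing $\min(L,j_1+d)$, and condition on the columns beyond $s_0$. We may assume $G_{s_0}$, since it is implied by $G_0$. By (2.10) there are $b^{q-r}$ candidates $k$, and they are nonzero because $|\boldsymbol j|>L$. The equations (2.11) involve at most two strips. By (P), they hold with probability at most $4b^{-q}$ for each candidate.

(iii) Let $\boldsymbol j,\tilde{\boldsymbol j}\in\mathcal J_\beta$ and $\boldsymbol t,\tilde{\boldsymbol t}\in\mathcal T$. Tildes mark quantities attached to $\tilde{\boldsymbol j}$. We claim that

$$
\mathbb E\Big[\mathbf 1_{G_{s_0}}\mathbb E^0_\beta\big[m_{\boldsymbol j}(\boldsymbol t)m_{\tilde{\boldsymbol j}}(\tilde{\boldsymbol t})\big]\Big]
\le2b^{-r-\tilde r}+\mathbf 1[\boldsymbol j=\tilde{\boldsymbol j},\ \boldsymbol t\sim\tilde{\boldsymbol t}]\,b^{-r}.
\tag{2.12}
$$

Linearly dependent vectors of shapes $\boldsymbol j$ and $\tilde{\boldsymbol j}$ exist only if the shapes coincide. Their ratio is then determined by their leading digits. By Lemma 2.5, such pairs account for the second term.

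For the other pairs, condition on the columns beyond $s_0$, and let $k\in V$ and $\tilde k\in\tilde V$ be linearly independent candidates. We may assume $q\le\tilde q$. Both vectors have their last nonzero entry in the row of $\beta$. So a suitable combination $k-\lambda\tilde k$ is nonzero and has its last nonzero entry in an earlier row.

The two systems (2.11) prescribe $(k-\lambda\tilde k)M_s$ for $q$ columns. This event is determined before $\beta$, and by (P) it has probability at most $2b^{-q}$. The system for $\tilde k$ then has $\mathbb P^0_\beta$-probability $b^{-\tilde q}$. By (2.10) there are at most $b^{q-r}b^{\tilde q-\tilde r}$ pairs of candidates. This proves (2.12).

Now bound $\mathbf 1_{B_\beta}$ by the sum of $m_{\tilde{\boldsymbol j}}(\tilde{\boldsymbol t})$ over $\tilde{\boldsymbol j}\in\mathcal J_\beta$ and $\tilde{\boldsymbol t}\in\mathcal B_{\tilde r}$. Using (2.12), (2.5), (2.8) and $\sum_{\mathcal T}1/\Pi(\boldsymbol t)\ll w^d$, we obtain

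$$
\mathbb E\,\mathbb E^0_\beta[S_\beta\mathbf 1_{B_\beta}]\ll Jw^d\cdot\frac{Jw^{d-1}}T+Jw^{d-2}\ll Jw^{d-2}.
$$

In the same way,

$$
\mathbb E\,\mathbb E^0_\beta[S_\beta^2]\ll(Jw^d)^2+J\cdot Jw^{2d}.\qquad ∎
$$

### 2.4. Upper bounds for point sets and sequences

**Theorem 2.7.** *Let $d\ge3$. For every $n\ge3$ there is a set $P\subset(0,1)^d$ of $n$ points, with first coordinates $(i-\frac12)/n$, $1\le i\le n$, such that*

$$
D^*(P)\le C_d\,\frac{(\log n)^{d-\frac98}(\log\log n)^2}{n}.
$$

*Proof.* Bounded values of $n$ are absorbed in the constant. For large $n$ we use the random net constructed above.

*Step 1: separating the allowed terms.* Regard $\boldsymbol x\in\mathbb G$ and $z\in\mathbb F_b^{(d-1)L}$ as independent parameters, and put

$$
Z_\beta(\boldsymbol x,z):=\mathbf 1_{G_{s_0}}\sum_{\boldsymbol j\in\mathcal J_\beta}b^{r(\boldsymbol j)}
\sum_{\substack{k\ \mathrm{of\ shape}\ \boldsymbol j\\ \boldsymbol t(k)\in\mathcal A_{r(\boldsymbol j)}}}
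\widehat\varphi_{\boldsymbol j}(\boldsymbol t(k))\chi(k\cdot z).
$$

This number is real, by the symmetry $k\mapsto-k$. It is determined by $\beta$ and the earlier blocks, and $|Z_\beta|\le S_\beta$.

Assume $G_0$. By construction, no assigned shape has a vector with bad leading digits. Since $m_{\boldsymbol j}$ is invariant under scalar multiplication, none has forbidden leading digits either. Lemma 2.1 thus gives

$$
\Big|\Delta(\boldsymbol x)-\sum_\beta Z_\beta(\boldsymbol x,z(\boldsymbol x))\Big|\ll L^{d-1}+Y_1,
\tag{2.13}
$$

where

$$
Y_1:=\mathbf 1_{G_0}\Bigg(\sum_{\substack{\boldsymbol j\ \mathrm{critical,}\\ \mathrm{unassigned}}}b^r\sum_{\boldsymbol t}\frac{m_{\boldsymbol j}(\boldsymbol t)}{\Pi(\boldsymbol t)}
+\sum_{\boldsymbol j\ \mathrm{assigned}}b^r\sum_{\boldsymbol t\in\mathcal E_r}\frac{m_{\boldsymbol j}(\boldsymbol t)}{\Pi(\boldsymbol t)}\Bigg).
$$

This variable does not depend on $\boldsymbol x$. By Lemma 2.6(ii) and (2.5),

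$$
\mathbb EY_1\ll\frac{L^{d-1}}R\,w^d+L^{d-1}w^{d-2}(\log w)^2\ll E.
\tag{2.14}
$$

*Step 2: the drift.* From the definition of the law of $\beta$,

$$
|\mathbb E_\beta Z_\beta|=\frac{|\mathbb E^0_\beta Z_\beta-\mathbb E^0_\beta[Z_\beta\mathbf 1_{B_\beta}]|}{1-\mathbb P^0_\beta(B_\beta)}
\le2|\mathbb E^0_\beta Z_\beta|+2\,\mathbb E^0_\beta[S_\beta\mathbf 1_{B_\beta}].
$$

Lemmas 2.5 and 2.2 show that $|\mathbb E^0_\beta Z_\beta|\ll Jw^{d-2}(\log w)^2$. The number of blocks, multiplied by $J$, is $O(L^{d-1})$. Hence, for all $\boldsymbol x$ and $z$ simultaneously,

$$
\sum_\beta|\mathbb E_\beta Z_\beta(\boldsymbol x,z)|\ll E+Y_2,\qquad
Y_2:=\sum_\beta\mathbb E^0_\beta[S_\beta\mathbf 1_{B_\beta}].
\tag{2.15}
$$

By Lemma 2.6(iii), $\mathbb EY_2\ll E$.

*Step 3: the martingale.* Put

$$
\delta_\beta:=Z_\beta-\mathbb E_\beta Z_\beta,\qquad
U:=\sum_\beta\Big(S_\beta^2+\tfrac32\,\mathbb E_\beta S_\beta^2\Big).
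$$

Then $\frac12\sum_\beta(\delta_\beta^2+\mathbb E_\beta\delta_\beta^2)\le U$ for all $\boldsymbol x$ and $z$. Since $\mathbb E_\beta S_\beta^2\le2\,\mathbb E^0_\beta S_\beta^2$, Lemma 2.6(iii) gives

$$
\mathbb EU\ll U_0:=L^{d-1}Jw^{2d}.
$$

The inequality $e^{y-y^2/2}\le1+y+y^2/2$ holds for all real $y$. It implies, for real $\lambda$,

$$
\mathbb E_\beta\exp\Big(\lambda\delta_\beta-\frac{\lambda^2}2\big(\delta_\beta^2+\mathbb E_\beta\delta_\beta^2\big)\Big)\le1 .
$$

Multiply over the blocks and apply Markov's inequality with both signs of $\lambda$. For fixed $\boldsymbol x$, $z$ and $\lambda,\tau>0$, we get

$$
\mathbb P\Big(\Big|\sum_\beta\delta_\beta(\boldsymbol x,z)\Big|>\frac\tau\lambda+\lambda U\Big)\le2e^{-\tau}.
\tag{2.16}
$$

For each fixed $\boldsymbol x$, the vector $z(\boldsymbol x)$ in (2.2) is uniformly distributed and independent of $M$, because $\sigma$ is. So (2.16) remains true with $z=z(\boldsymbol x)$.

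Take $\tau:=\log(20b^{dL})\asymp Lw$ and $\lambda:=(\tau/U_0)^{1/2}$. A union bound over $\mathbb G$ shows that, with probability at least $9/10$,

$$
\max_{\boldsymbol x\in\mathbb G}\Big|\sum_\beta\delta_\beta(\boldsymbol x,z(\boldsymbol x))\Big|\le(\tau U_0)^{1/2}\Big(1+\frac U{U_0}\Big).
\tag{2.17}
$$

Since $R\asymp w^2$ and $L\asymp w^7$,

$$
(\tau U_0)^{1/2}\asymp L^{d-\frac32}w^{d+\frac32}\asymp L^{d-1}w^{d-2}\le E.
$$

*Step 4: conclusion.* By Lemma 2.6(i), $G_0$ has probability at least $9/10$. Each of $Y_1$, $Y_2$ and $U$ is at most ten times its mean with probability at least $9/10$. Hence there is a choice of $M$ and $\sigma$ for which these four events and (2.17) all hold. For this choice, (2.13)–(2.17) and rounding to the grid give

$$
\sup_{\boldsymbol x\in[0,1]^d}|\Delta(\boldsymbol x)|\ll E.
$$

The first coordinates of the points of $X$ are $(i-\frac12)/N$, $1\le i\le N$. Keep the $n$ points with $y_1<n/N$, and multiply their first coordinates by $N/n$. The resulting set $P$ satisfies

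$$
|P\cap[\boldsymbol 0,\boldsymbol x)|-nx_1\cdots x_d=\Delta(nx_1/N,x_2,\dots,x_d).
$$

In view of (2.1), the theorem follows. ∎

**Corollary 2.8.** *For every $s\ge2$ there is an infinite sequence in $(0,1)^s$ that satisfies (1.4) for all $n\ge3$.*

*Proof.* Let $d=s+1$ and $n_k=2^{2^k}$ for $k\ge1$. Order the $n_k$-point set of Theorem 2.7 by its first coordinate, and then delete that coordinate. Every initial segment $P'$ of the resulting list satisfies $|P'|\,D^*(P')\ll\Lambda_d(n_k)$.

Concatenate these lists. If the $n$th term belongs to the $k$th list, then $\log n_k\le2\log n$. Therefore

$$
nD^*(P_n)\ll\sum_{h\le k}\Lambda_d(n_h)\ll\Lambda_d(n_k)\ll\Lambda_d(n).\qquad ∎
$$

## 3. Numerical integration

### 3.1. Quadratures with equal weights

For $u\subset\{1,\dots,d\}$ write $D^u:=\prod_{l\in u}\partial/\partial x_l$. For a function $f$ on $\mathbb R^d$ whose derivatives $D^uf$ are all continuous, define its mixed variation by

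$$
\operatorname{Var}(f):=\sum_{u\ne\emptyset}\int_{\mathbb R^u}|D^uf(\boldsymbol z_u,\boldsymbol 0)|\,\mathrm d\boldsymbol z_u .
$$

**Theorem 3.1.** *For $d\ge3$ and $n\ge3$ there are nodes $\boldsymbol x_1,\dots,\boldsymbol x_n\in\mathbb R^d$ for which the quadrature (1.1) satisfies*

$$
|I(f)-I_n(f)|\ll n^{-1}\Lambda_d(n)\operatorname{Var}(f)
$$

*whenever $\operatorname{Var}(f)<\infty$.*

*Proof.* Apply the inverse of the normal distribution function to every coordinate of the set $P$ from Theorem 2.7. By inclusion–exclusion, the quadrature integrates the indicator of any product of intervals with error at most $2^dD^*(P)$. The fundamental theorem of calculus gives

$$
f(\boldsymbol x)=f(\boldsymbol 0)+\sum_{u\ne\emptyset}\int_{\mathbb R^u}D^uf(\boldsymbol z_u,\boldsymbol 0)\prod_{l\in u}\big(\mathbf 1[0\le z_l<x_l]-\mathbf 1[x_l\le z_l<0]\big)\,\mathrm d\boldsymbol z_u .
\tag{3.1}
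$$

For fixed $\boldsymbol z_u$, the product is, up to sign, such an indicator. Now apply $I-I_n$ under the integral sign. ∎

### 3.2. Assembled quadratures

For $0<\theta<1$, let $W^1_1(\mathbb R^d,g^\theta)$ be the space of continuous functions whose weak derivatives satisfy

$$
\|f\|_\theta:=\sum_u\int_{\mathbb R^d}|D^uf(\boldsymbol x)|\,g(\boldsymbol x)^\theta\,\mathrm d\boldsymbol x<\infty .
$$

The following construction is the assembling method of [9], with the sets of Theorem 2.7 as input.

**Theorem 3.2.** *For $d\ge3$, $0<\theta<1$ and $n\ge3$ there is a quadrature $I_n^\gamma$, with at most $n$ nodes and positive weights, such that*

$$
|I(f)-I_n^\gamma(f)|\ll n^{-1}\Lambda_d(n)\|f\|_\theta,\qquad f\in W^1_1(\mathbb R^d,g^\theta).
$$

*Proof.* On the unit cube, (3.1) and the trace inequality $|h(0)|\le\int_0^1(|h|+|h'|)$ give the Koksma–Hlawka inequality in the form

$$
\Big|\int_{[0,1]^d}h-\frac1{|P|}\sum_{\boldsymbol y\in P}h(\boldsymbol y)\Big|\ll D^*(P)\sum_u\|D^uh\|_{L_1([0,1]^d)} .
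$$

This holds for smooth $h$ and extends by density.

Let $Q_{\boldsymbol k}:=\boldsymbol k+[0,1]^d$ for $\boldsymbol k\in\mathbb Z^d$. Each $D^ug$ is a polynomial multiple of $g$, and $\theta<1$. So there is $\delta>0$ with

$$
\sum_u\|D^u(fg)\|_{L_1(Q_{\boldsymbol k})}\ll e^{-2\delta\|\boldsymbol k\|_2^2}\|f\|_\theta .
$$

Put $n_{\boldsymbol k}:=\lfloor\varrho ne^{-\delta\|\boldsymbol k\|_2^2}\rfloor$, where $\varrho^{-1}:=\sum_{\boldsymbol k}e^{-\delta\|\boldsymbol k\|_2^2}$. Then $\sum_{\boldsymbol k}n_{\boldsymbol k}\le n$.

If $n_{\boldsymbol k}\ge3$, integrate $fg$ over $Q_{\boldsymbol k}$ with a translate of the $n_{\boldsymbol k}$-point set of Theorem 2.7. Otherwise omit this cube. In either case the error on $Q_{\boldsymbol k}$ is

$$
\ll\frac{\Lambda_d(n)}{n_{\boldsymbol k}+1}\,e^{-2\delta\|\boldsymbol k\|_2^2}\|f\|_\theta
\ll\frac{\Lambda_d(n)}n\,e^{-\delta\|\boldsymbol k\|_2^2}\|f\|_\theta .
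$$

Summation over $\boldsymbol k$ finishes the proof. ∎

## 4. Comparison with other point sets

Levin [12] proved that the classical order is exact for Halton's sequence and for some known digital constructions. In those results the bases are fixed, and the constants depend on them. Here the base tends to infinity, so there is no conflict.

For the smooth discrepancy of even order $\alpha$, Temlyakov [20] proved the lower bound $n^{-\alpha}(\log n)^{d-1}$ for quadratures whose weights have a bounded absolute sum. The kernel in that problem is even. Our Lemma 2.2 depends on cancellation in a sine series, which has no counterpart there.

The assumption $d\ge3$ is necessary by Schmidt's theorem. It enters the proof in Lemma 2.3 and in the distribution of the critical shapes over $O(L^2/R)$ blocks with $O(RL^{d-3})$ shapes each.

The construction is probabilistic, and we do not claim that the saving $1/8$ is best possible. The exact order of $D_n^*(d)$ remains unknown for $d\ge3$. In particular, our argument does not decide whether the exponent $d/2$ can be attained.
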